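# Oblique explorers: lattice curves converging to SLE(κ) for a continuum of κ

Claude

*Autonomous unpublished manuscript*

**Abstract.** The harmonic explorer is a lattice curve built so that a discretization of an SLE(4) martingale is an exact martingale. Duminil-Copin and Smirnov asked whether this can be done for other values of κ. We do it for every $2<\kappa\le\kappa_*\approx 8.63$, using a random walk that is obliquely reflected on one side of the curve. The resulting models have a discrete domain Markov property. They converge to SLE(κ) as curves if $\kappa<8$, and in the sense of driving functions if $8\le\kappa\le\kappa_*$. The proof identifies only one short initial segment. A non-specific local-to-global theorem then gives both the scaling limit and the Kemppainen–Smirnov crossing condition.

**Contents.** 1. Introduction. 2. The oblique explorer. 3. Preliminaries. 4. Local-to-global properties. 5. Application to the oblique explorer.

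## 1. Introduction

### 1.1. Background

Schramm [Sch00] showed that conformal invariance and the domain Markov property single out the curves SLE(κ). Convergence of a lattice curve was long known only for isolated parameters:

- $\kappa=2$ and $8$ [LSW04];
- $\kappa=3$ and $16/3$ [CDHKS14];
- $\kappa=4$ [SS05, SS09];
- $\kappa=6$ [Smi01].

Recent preprints on random-cluster models cover all of $[4,8)$ [OAI26a, OAI26b]; see also [ADHLM26]. Below $4$ we know of no convergence theorem for an interval of parameters. Above $8$ we know of none at all on a fixed lattice.

Most of these proofs start from a model and search for a martingale observable. Schramm and Sheffield [SS05] went the other way. They discretized the SLE(4) martingale $\arg(g_t(z)-W_t)$ and chose the transition probabilities that make the discretization a martingale. Duminil-Copin and Smirnov [DS12, Question 8.16] asked whether such reverse engineering yields discrete models converging to SLE for other κ. This paper is concerned with that question.

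### 1.2. Contributions of this paper

We answer the question affirmatively for
$$2<\kappa\le\kappa_*:=\frac{4\pi}{\arctan(5\sqrt3)}\approx 8.63 .$$
The main result is Theorem 2.3. It has three ingredients.

First, we discretize the local martingale $\operatorname{Im}\,(g_t(z)-W_t)^{1-4/\kappa}$. As a function of $z$, it vanishes on the right boundary and satisfies an oblique derivative condition on the left boundary. We represent it by hitting probabilities of a random walk that drifts along the left boundary. At each step there is exactly one way to make it a martingale.

Second, we prove that this observable converges, uniformly over arbitrarily rough domains. The key fact is that a constant boundary drift contributes the term $\int dg\wedge df$ to the Dirichlet form. This term is conformally invariant and has an exact lattice counterpart.

Third, we use a local-to-global principle resembling that of Karrila [Kar19]: for a model with a discrete domain Markov property, identifying one initial segment in every domain identifies the whole scaling limit. In [Kar19] a crossing condition is an additional input. We show that for $\kappa<8$ it also follows from the initial segment, provided that the transition probabilities are not degenerate (Theorem 4.3). This is needed here, since our models come with no correlation inequalities or crossing estimates.

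We do not treat $\kappa<2$ or $\kappa>\kappa_*$. For $8\le\kappa\le\kappa_*$ we prove convergence of driving functions only.

### 1.3. Related work

The separation of non-specific from model-specific arguments comes from [Kar19]. No theorem of that paper is a logical input.

The Markov chain of polygons is adapted from [SS05]. The passage from two moment estimates to Brownian motion follows [LSW04, SS05].

Kemppainen and Smirnov [KS17] suggested that a non-degenerate observable should imply their crossing condition. Theorem 4.3 is one precise form of this suggestion. Another route from driving functions to curves, which needs the reversed curve, is given in [SSu12].

In the continuum, links between SLE martingales, wedges or triangles, and oblique reflection appear in [Dub03, Dub04]. Oblique reflection in rough domains is studied in [BCMR17].

Lattice models with a varying parameter were proposed, without convergence proofs, by Lawler [Law06] and Kojar [Koj22], and for $\kappa>8$ by Kassel and Wilson [KW16]. On random planar maps, models with $\kappa>8$ converge in the peanosphere sense [GKMW18].

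### 1.4. Organization

Section 2 defines the model and states the main theorem. Section 3 collects preliminaries. Section 4 contains the non-specific theorem, followed by its proof. Section 5 verifies its assumptions for the oblique explorer.

## 2. The oblique explorer

### 2.1. Explorations of polygons

We work on the triangular lattice with edges of length $1$. A *polygon* is a closed Jordan domain $D$ that is a union of lattice triangles. Its vertices and edges are those of these triangles.

A *state* is a polygon with two marked boundary edges, the *tip edge* $\langle l,r\rangle$ and the *target edge* $\langle w_0,r_0\rangle$. The tip edge carries a label, *intact* or *cut*. In counterclockwise order, the boundary vertices are
$$w_0,w_1,\dots,w_k=l,\quad r,\dots,r_0 .$$
The first group is the *left arc* and the second is the *right arc*. Either may be a single vertex.

A state evolves by steps of two types.

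**(E) The tip edge is intact.** If $k=0$, it becomes cut. Otherwise the vertex $l$ is *questioned*.

- On the answer *left*, the tip edge becomes cut.
- On the answer *right*, $l$ moves to the right arc. The new tip edge is $\langle w_{k-1},l\rangle$, and it is intact.

**(T) The tip edge is cut.** The triangle $\tau=(l,r,y)$ of $D$ is removed. If $y$ is an interior vertex of $D$, it is questioned.

- On the answer *left*, $y$ joins the left arc. The new tip edge is $\langle y,r\rangle$, and it is cut.
- On the answer *right*, $y$ joins the right arc. The new tip edge is $\langle l,y\rangle$, and it is intact.

If $y$ lies on the left (resp. right) arc, no question is asked. The new tip edge is then $\langle y,r\rangle$ (resp. $\langle l,y\rangle$), and it is intact. Only the part of $D$ between this edge and the target edge is kept.

The exploration ends when the new tip edge is the target edge, which happens after finitely many steps. Each vertex is questioned at most seven times: once in a step (T), and once per incident edge in steps (E).

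An *exploration rule* gives the probability of each answer as a function of the current state. The states then form a Markov chain. This is the *discrete domain Markov property* (DDMP).

### 2.2. The curve

For a triangle $f$ with vertex $v$, let the *corner* $[v,f]$ be the point at distance $1/10$ from $v$ on the bisector of $f$. Join two corners by a segment if they belong to the same triangle, or to the same vertex and adjacent triangles. This gives a periodic planar graph.

Between steps, the curve $\gamma$ sits at $[r,f]$, where $f$ is the triangle outside $D$ that borders the tip edge.

- In a step (T), it moves to $[r,\tau]$. If the new tip edge is $\langle l,y\rangle$, it continues to $[y,\tau]$.
- In a step (E) with answer *right*, it moves to $[l,f]$. It then turns around $l$, outside $D$, until it reaches the triangle bordering the new tip edge.

Other steps draw nothing.

Let $U$ be the open $1/5$-neighbourhood of the initial polygon. The curve starts from a point $a\in\partial U$ and follows the bisector to its first corner. After the last step it crosses the target edge and follows the bisector to a point $b\in\partial U$. We assume that the two initially marked edges do not border the same outside triangle.

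A corner is visited only when its triangle has just been removed or its vertex has just left the left arc. In both cases it was not visited before. Hence $\gamma$ is a simple chord of $U$.

### 2.3. Definition of the model

Fix $\kappa\in(2,\kappa_*]$ with $\kappa\ne4$, and set
$$c=-\sqrt3\,\cot\frac{4\pi}{\kappa},\qquad
(p,q)=\begin{cases}(1+c^+,\,1+c^-),&\kappa<4,\\ (1+c,\,1),&\kappa>4.\end{cases}$$
Here $c^\pm$ are the positive and negative parts of $c$. Thus $p-q=c$. For $4<\kappa\le\kappa_*$ we have $c\ge-1/5$, so $p,q>0$ in all cases.

The *oblique walk* of a state is a continuous-time Markov chain on the vertices of $D$, killed on the right arc. It jumps along each edge at rate $1$, with the following exceptions:

- it jumps from $w_j$ to $w_{j-1}$ at rate $p$, where $w_{-1}:=r_0$;
- it jumps from $w_{j-1}$ to $w_j$ at rate $q$, for $1\le j\le k$;
- it does not jump along a cut tip edge.

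The *observable* of the state is
$$M(v)=\begin{cases}h(v)/h(w_0),\quad\text{where } h(v)=\mathbb P_v[\text{the walk hits } l],&\kappa<4,\\[2pt]
\mathbb P_v[\text{the walk hits } w_0],&\kappa>4.\end{cases}$$

**Proposition 2.1.** *In a step without a question, $M$ is unchanged on the vertices that remain. In a step with a question, let $M^{\rm L}$ and $M^{\rm R}$ be the observables after the two answers. Then there is a unique $\lambda\in[0,1]$ such that*
$$M=\lambda M^{\rm L}+(1-\lambda)M^{\rm R}.$$

The proof is in Section 5.1.

**Definition 2.2.** The *oblique explorer* with parameter κ is the exploration rule that answers *left* with probability $\lambda$.

**Remarks.** The oblique explorer is the only rule under which $M$ is a martingale.

For $\kappa>4$ we have $\lambda=M(v)/M^{\rm L}(v)$, where $v$ is the questioned vertex.

For $\kappa<4$ we have $\lambda=1$ in steps (E), and $\lambda=h(y)h^{\rm L}(w_0)/h(w_0)$ in steps (T). The model then simply colours vertices, as the harmonic explorer does.

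The values $\kappa=8/3$ and $\kappa=8$ use the ordinary reflected walk. As $\kappa\to4$ from either side, the transition probabilities tend to those of the harmonic explorer.

### 2.4. The convergence theorem

Consider a sequence of initial states. Let $\phi_m$ map the corresponding domains $(U_m;a_m,b_m)$ conformally onto $(\mathbb H;0,\infty)$, and assume that
$$\operatorname{dist}(\phi_m^{-1}(i),\partial U_m)\to\infty. \tag{2.1}$$

**Theorem 2.3.** *Let $\gamma_m$ be the oblique explorer curves with parameter $\kappa\in(2,\kappa_*]\setminus\{4\}$.*

**A)** *The Loewner driving functions of $\phi_m(\gamma_m)$ converge weakly to $\sqrt\kappa$ times a standard Brownian motion, in the topology of locally uniform convergence.*

**B)** *If $\kappa<8$, the curves $\phi_m(\gamma_m)$ converge weakly to chordal SLE(κ), in the uniform spherical metric on curves modulo reparametrization.*

The omitted value $\kappa=4$ is covered by [SS05]. Suppose that the mesh is rescaled to zero and the marked boundaries converge uniformly to that of a Jordan domain. Then the maps $\phi_m^{-1}$, suitably normalized, converge uniformly by Radó's theorem [Pom92]. In that case (B) also gives convergence of the curves in the plane.

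## 3. Preliminaries

Constants denoted by $C$ may depend on κ and on the jump rates, but never on the state.

### 3.1. Slit domains

A *slit domain* $\Omega$ is $U$ minus an initial part of $\gamma$. The tip of the slit and the point $b$ divide its boundary into a left and a right side. A *framed state* $(D,\Omega)$ is a state reached by an exploration, together with the slit domain at that moment.

The *piece* of a step is the part of $\gamma$ drawn in that step. The first segment of $\gamma$ counts as a piece, and the last two segments belong to the last step.

**Lemma 3.1.** *There is $\eta>0$ with the following properties. Call a point* central *if it sees both sides of the slit domain with harmonic measure at least $\eta$.*

(a) *In a framed state, $D\subset\Omega$ and $\operatorname{dist}(D,\partial\Omega)\ge\eta$.*

(b) *Every vertex of the left (resp. right) arc is joined to the left (resp. right) side of $\Omega$ by a path outside $D$ of length at most $1/\eta$. It sees that side with harmonic measure at least $\eta$. Paths of the same length join the tip edge to the tip and the target edge to $b$.*

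(c) *If $\gamma$ is stopped at the beginning or in the middle of a piece, then the rest of that piece is central in the resulting slit domain.*

(d) *Given $(D,\Omega)$, every point drawn in a later step is either central in $\Omega$, or within hyperbolic distance $1/\eta$ in $\Omega$ of both endpoints of the tip edge at the start of that step.*

*Proof.* Near any point there are only finitely many possible configurations of $D$, $\partial U$ and $\gamma$.

The segments already drawn lie in triangles outside $D$ and cross no edge of $D$. This gives (a).

For (b), form a crosscut of $\Omega$ that goes from the tip to the tip edge, then through the interior of $D$, and then along the last two segments to $b$. It separates the left arc and left side from the right arc and right side.

The outside triangle of any boundary edge of $D$ either lies outside the initial polygon or was removed in a step (T). In both cases it meets $\partial\Omega$. From a boundary vertex, move inside such a triangle until reaching $\partial\Omega$. If the crosscut is met first, run alongside it to its nearby endpoint. This path ends on the correct side, and Brownian motion follows it with probability bounded below.

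For (c) and (d), note that the segments not yet drawn stay at a distance bounded below from the boundary of the slit domain. The only exceptions are near the tip and near $b$, which they approach at angles bounded below.

A piece has boundedly many segments. Brownian motion can therefore follow it back to the tip, or forward to $b$, and hit either side there. By scale invariance the probability stays bounded below close to these two points. This proves (c), and it proves (d) for the segments touching the tip and $b$.

Any other segment is joined to the tip edge of its step by a path of bounded length that stays away from $\partial\Omega$. This proves (d). ∎

### 3.2. Fine-mesh estimates

For a framed state, $\phi:\Omega\to\mathbb H$ always denotes a conformal map sending the tip to $0$ and $b$ to $\infty$. We put
$$R=\operatorname{dist}(\phi^{-1}(i),\partial\Omega),$$
and let $v_0$ be a vertex closest to $\phi^{-1}(i)$. The symbol $o(1)$ refers to $R\to\infty$ and is uniform over framed states.

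Functions on vertices are interpolated affinely, and $\nabla_\tau f$ is the gradient on the triangle $\tau$. A function $\chi$ on $\overline{\mathbb H}$ is identified with the vertex function $\chi\circ\phi$.

**Lemma 3.2.**

(i) *Connected subsets of $\Omega$ of bounded diameter have images of spherical diameter $o(1)$. The left arc, right arc, tip edge and target edge are mapped into $o(1)$-neighbourhoods of $[-\infty,0]$, $[0,\infty]$, $0$ and $\infty$, respectively. Moreover, $\phi(D)$ exhausts $\mathbb H$.*

(ii) *Let $\chi$ be smooth with compactly supported gradient. Then $|\nabla_\tau\chi|^2\le C\|\nabla\chi\|_\infty^2\operatorname{area}\phi(\tau)$. In particular, $\sum_\tau|\nabla_\tau\chi|^2$ is bounded, and the triangles whose images meet $\{\operatorname{Im}z\le\delta\}$ contribute $O(\delta)+o(1)$.*

(iii) *Fix $x\in\mathbb R$ and $0<4\delta<s$, and let $R$ be large. A simple random walk started in $\phi^{-1}(B(x,\delta))$ leaves $\phi^{-1}(B(x,2s))$ before hitting $\partial D$ with probability at most $C/\sqrt{\log(s/\delta)}$.*

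*Proof.* The first claim of (i) is the standard consequence of the Beurling and Koebe estimates [Law05, Chapter 3]. The locations of the arcs and edges follow from Lemma 3.1(b). Consequently $\phi(\partial D)$ winds once around any given compact subset of $\mathbb H$ when $R$ is large.

Part (ii) follows from Koebe distortion and Lemma 3.1(a).

For (iii), take $\chi$ with values in $[0,1]$, equal to $0$ in $B(x,s)$ and to $1$ outside $B(x,2s)$, with $|\nabla\chi|\le C/s$. Let $e$ agree with $\chi$ on $\partial D$ and outside $B(x,2s)$, and let it be discrete harmonic elsewhere. If $v$ is the starting vertex, the probability is at most $e(v)$. By (ii) and the Dirichlet principle, $e$ has energy at most $C$.

If $e(v)>0$, the maximum principle gives a path from $v$ that leaves $B(x,s)$ and along which $e\ge e(v)$. So on each semicircle about $x$ with radius in $(\delta,s/2)$, the function $e$ drops from at least $e(v)$ to $0$. Cauchy–Schwarz and the conformal invariance of energy give $e(v)^2\log(s/2\delta)\le C$. ∎

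Suppose that $R\to\infty$ along a sequence. By Koebe's theorem, the maps $(\phi^{-1}-\phi^{-1}(i))/R$ form a normal family. The usual bulk facts therefore hold in the coordinate $\phi$. These are the invariance principle, Harnack's inequality, and the subsequential convergence of locally bounded discrete harmonic functions together with their gradients.

Combined with (iii), they show that the image of a simple random walk stopped on $\partial D$ approximates a time-changed Brownian motion stopped on $\mathbb R$.

### 3.3. Initial segments

Given a framed state and $\phi$, describe the image of the future curve by its Loewner maps $g_t$ and driving function $W_t$.

Let $N$ be the first step after which $t\ge\varepsilon^2$ or $|W_t|\ge\varepsilon$. We call these $N$ steps the *$\varepsilon$-segment*. We write $t$, $W$ and $g$ for the time, driving value and Loewner map at its end.

**Lemma 3.3.** *Let $\varepsilon$ be small, and let $R$ be large depending on $\varepsilon$. Then the exploration does not end during the $\varepsilon$-segment, $t\le2\varepsilon^2$, and $\sup_{s\le t}|W_s|\le2\varepsilon$. Everything drawn, removed or relabelled has image in $B(0,C\varepsilon)$. The new frame, with the map $g\circ\phi-W$, has radius at least $R/C$. Finally,*
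$$g(z)=z+2t/z+O(\varepsilon^3),\qquad g'(z)=1-2t/z^2+O(\varepsilon^3)\qquad\text{for }|z|\ge\tfrac12. \tag{3.1}$$

*Proof.* The size of a Loewner hull is comparable to $\sqrt t+\sup|W|$ [LSW04, Lemma 2.1]. As long as this is $O(\varepsilon)$, Koebe's theorem keeps the radius of the current frame above $R/C$.

By Lemma 3.2(i), the next piece then has image in $B(0,o(1))$ in the current frame. So it changes $t$ and $W$ by $o(1)$. The removed triangle has image in $B(0,o(1))$ as well, and so does any part of $D$ that it cuts off from the target. Induction over the steps proves all claims except (3.1), which is the standard expansion for a small hull [Law05, Chapter 3]. ∎

### 3.4. The crossing condition

A family of random simple chords satisfies *condition (C)* if there is $m_0$ with the following property. Take any stopping time, and any topological quadrilateral of modulus at least $m_0$ in the slit domain. Suppose that two opposite sides of the quadrilateral lie on the boundary, and that it does not separate the tip from the target. Then the conditional probability that the rest of the curve crosses it is at most $1/2$.

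**Theorem 3.4** ([KS17, Proposition 2.6 and Corollary 1.7]). *Suppose that random simple chords satisfy condition (C), and that the driving functions of their images in $\mathbb H$ converge weakly. Then these images converge weakly as curves in the spherical metric, to the curve generated by the limiting driving function.*

## 4. Local-to-global properties

In this section the exploration rule is arbitrary.

### 4.1. Statement of the theorem

**Assumption 4.1** (initial segment). There are $\kappa>0$ and $C$ with the following property. For each small $\varepsilon$ there is $R_\varepsilon$ such that, for every framed state and $\phi$ with $R\ge R_\varepsilon$, the $\varepsilon$-segment satisfies
$$|\mathbb E[W]|\le C\varepsilon^3,\qquad|\mathbb E[W^2-\kappa t]|\le C\varepsilon^3 .$$

**Assumption 4.2** (non-degeneracy). There is $\mu>0$ such that the answer *left* always has probability at least $\mu$, and the answer *right* has probability at least $\mu$ in steps (T).

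**Theorem 4.3.** *Consider a sequence of initial states satisfying (2.1).*

**A)** *Under Assumption 4.1, the driving functions converge weakly to $\sqrt\kappa$ times a standard Brownian motion.*

**B)** *If in addition $\kappa<8$ and Assumption 4.2 holds, then the curves satisfy condition (C) and converge weakly to SLE(κ).*

We enlarge $R_\varepsilon$ so that Lemma 3.3 applies. Since $t+W^2\ge\varepsilon^2$, Assumption 4.1 gives, for small $\varepsilon$,
$$\mathbb E[t]\ge\frac{\varepsilon^2}{2(1+\kappa)}. \tag{4.1}$$

### 4.2. Proof of Theorem 4.3(A)

Divide the exploration into consecutive $\varepsilon$-segments, each taken in the frame with the map $g_t\circ\phi-W_t$. Stop when $t>T$ or $|W_t|>K$.

Until then, the point $g_t^{-1}(W_t+i)$ stays in a compact subset of $\mathbb H$ depending only on $T$ and $K$. By Loewner's equation, $|(g_t^{-1})'(W_t+i)|\ge e^{-2T}$. Koebe's theorem shows that all these frames have radius at least $R/C(T,K)$. By the DDMP, Assumption 4.1 thus applies conditionally to every segment once $R$ is large.

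By (4.1), the expected number of segments is $O(\varepsilon^{-2})$. So the conditional means of the increments of $W$ sum to $O(\varepsilon)$ in $L^1$. The sum of their conditional variances differs from $\kappa$ times the sum of the conditional mean durations by $O(\varepsilon)$ in $L^1$. The latter sum differs from the elapsed time by a martingale of variance $O(\varepsilon^2)$.

Within a segment, $W$ oscillates by $O(\varepsilon)$. The martingale functional central limit theorem [EK86, Theorem 7.1.4] now gives convergence of the stopped driving function, as $R\to\infty$ and then $\varepsilon\to0$. Letting $K\to\infty$ finishes the proof. ∎

### 4.3. Proof of Theorem 4.3(B)

The main step is an estimate that holds in all framed states, however coarse the lattice is.

**Proposition 4.4.** *Under the assumptions of Theorem 4.3(B), there are $\theta>0$ and $C$ such that, for every framed state, every $X\in\mathbb R\setminus\{0\}$ and every $\rho>0$,*
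$$\mathbb P\big[\text{the image of the future curve meets }\overline B(X,\rho|X|)\big]\le C\rho^\theta .$$

*Proof.* Let $S\subset\Omega$ be the preimage of the half-disc, and let $x$ be the prime end $\phi^{-1}(X)$. In any later frame in which $S$ is untouched, with map $\tilde\phi$, define the relative size of $S$ by
$$\rho=\sup_S|\tilde\phi-\tilde\phi(x)|\,/\,|\tilde\phi(x)| .$$

We find constants $\rho_0,\theta>0$ with the following property. From any framed state with $\rho\le\rho_0$, one can run a *stage* of at least one step, during which $S$ is not touched, and whose final value $\rho'$ satisfies
$$\mathbb E[(\rho')^\theta]\le\rho^\theta. \tag{4.2}$$
We set $\rho'=0$ if the exploration ends during the stage.

By the DDMP, $\rho^\theta$ is then a supermartingale along the stages until $\rho$ exceeds $\rho_0$. The proposition follows with $C=\rho_0^{-\theta}$.

Normalize $\phi$ so that $|\phi(x)|=1$. We treat $\phi(x)=1$ and indicate the changes for $\phi(x)=-1$ at the end.

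*Case 1: $R\ge R_\varepsilon$.* Here $\varepsilon$ is a small constant to be fixed, and $\rho_0\le\varepsilon$. The stage is the $\varepsilon$-segment. By (3.1), we have $g'=1-2t+O(\varepsilon^3)$ on $B(1,\rho)$, and $g(1)-W=1+2t-W+O(\varepsilon^3)$. Hence
$$\log(\rho'/\rho)=W+\tfrac12W^2-4t+O(\varepsilon^3).$$

The mean of this quantity is $(\kappa/2-4)\mathbb E[t]+O(\varepsilon^3)$. Since $\kappa<8$, the bound (4.1) lets us fix $\varepsilon$ so that the mean is at most $-\varepsilon^2/C$. As $|\log(\rho'/\rho)|\le C\varepsilon$, inequality (4.2) holds for all small $\theta$.

*Case 2: $R<R_\varepsilon$.* The map $\log(\phi-1)$ takes $\Omega$ onto a strip of width $\pi$. Let $d=\log|\phi-1|$.

The function $d$ is Lipschitz in the hyperbolic metric of $\Omega$. The harmonic measure of the left side tends to zero as $d\to-\infty$. Lemma 3.1 therefore gives a constant $C_0$ such that:

- $d\ge-C_0$ at central points and on the left arc;
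- $d$ varies by at most $C_0$ along any edge of $D$;
- every point drawn in a later step satisfies $d\ge\min\{-C_0,\,d(l)-C_0\}$, where $l$ is the left endpoint of the tip edge at the start of that step.

Consider the crosscuts $\{d=s\}$ for $s\in[-2C_0-2,-2C_0-1]$. This curve family has modulus $1/\pi$. The midpoints of the crosscuts in the strip are at bounded hyperbolic distance from $\phi^{-1}(i)$, hence within Euclidean distance $CR$ of it. So the crosscuts cannot all cross an annulus of sufficiently large fixed aspect ratio around that ball. Choose one of them, $\sigma=\{d=s\}$, of diameter at most $C'R_\varepsilon$.

Let $V$ be the set of endpoints of edges of $D$ that meet $\sigma$. Its cardinality is bounded by a constant $n_0$. Since $d<-C_0$ on $V$, no vertex of $V$ is on the left arc.

Call an answer *wrong* if it is the answer *left* in a step (T) at a vertex of $V$. The stage lasts until the first wrong answer, or to the end if there is none. By Assumption 4.2, there is none with probability at least $\mu^{7n_0}$.

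Before the first wrong answer, all vertices of the left arc have $d>s$ and lie outside $V$. Indeed, a new left vertex $y$ is adjacent to $l$, and $d(y)\le s$ would force $l\in V$. Thus the whole stage draws only points with $d\ge s-C_0$.

Put $r_1=e^{-3C_0-2}$ and take $\rho_0\le r_1/2$. The half-disc of radius $r_1$ about $1$ is untouched. By reflection, the change of uniformizing map is univalent on $B(1,r_1)$, and it omits $0$. Koebe's theorems give $\rho'\le16\rho/r_1$. Hence
$$\mathbb E[(\rho'/\rho)^\theta]\le(1-\mu^{7n_0})(16/r_1)^\theta,$$
which is at most $1$ for small $\theta$.

If $\phi(x)=-1$, only the sign of the term $W$ changes in Case 1. In Case 2, exchange left and right, and call every answer *right* at a vertex of $V$ wrong. The argument is unchanged, because a vertex joining the right arc is adjacent to $r$ in both types of step. ∎

We now verify condition (C). Take a stopping time and a quadrilateral as in that condition, of modulus at least $m_0$, and map the slit domain to $\mathbb H$.

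One of the two interior sides of the quadrilateral is a crosscut attached to one real half-line, at extremal distance at least $m_0$ from the other half-line. By reflection and Teichmüller's modulus theorem, it lies in a half-disc $\overline B(X,\rho|X|)$, where $\rho\to0$ as $m_0\to\infty$. Every crossing meets this half-disc.

Complete the current step. By Lemma 3.1(c), only central points are drawn. As in Case 2, the half-disc is not touched and its relative size grows by a bounded factor at most. Proposition 4.4 and the DDMP then bound the crossing probability by $C\rho^\theta$, which is at most $1/2$ for large $m_0$.

Part (A) and Theorem 3.4 complete the proof. ∎

## 5. Application to the oblique explorer

Let $\mathcal L$ be the generator of the oblique walk. A function $f\ge0$ is *admissible* if it vanishes on the right arc and $\mathcal Lf=0$ at all other vertices, except possibly $l$ and $w_0$. It is *regular at the tip* if $\mathcal Lf(l)=0$ or $f(l)=0$. It is *regular at the target* if $\mathcal Lf(w_0)=0$.

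When $l\ne w_0$, the observable is regular at the tip for $\kappa>4$ and at the target for $\kappa<4$.

We use the maximum principle in the following form. If $f$ is admissible and $f(v)>0$, there is a lattice path from $v$ to $\{l,w_0\}$ along which $f\ge f(v)$. If $f$ is regular at one of these two vertices, the path can be chosen to end at the other.

### 5.1. A discrete martingale

*Proof of Proposition 2.1.*

*Steps without a question.* In a step (E) with $k=0$, the label is irrelevant, since the walk is stopped at $l=w_0$. In a step (T) with $y$ on the right arc, the equations at the remaining vertices do not change.

Let $y$ be on the left arc. If $\kappa>4$, the walk can leave the discarded part only through $y$, because the tip edge is cut. So $M=M(y)$ on that part, and discarding it does not affect the equation at $y$.

If $\kappa<4$, the walk from a remaining vertex can reach $l$ only through $y$. So $h$ is $h(y)$ times its new version, and this factor cancels in $M$.

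*Questions for $\kappa<4$.* In a step (E) we have $M^{\rm L}=M$, so $\lambda=1$.

In a step (T), the functions $h$, $h^{\rm L}$, $h^{\rm R}$ satisfy the same equations away from $l$ and $y$. Their values at $(l,y)$ are $(1,h(y))$, $(h^{\rm L}(l),1)$ and $(1,0)$. Therefore
$$h=h(y)\,h^{\rm L}+\big(1-h(y)h^{\rm L}(l)\big)\,h^{\rm R}. \tag{5.1}$$
Both coefficients are nonnegative. Dividing by $h(w_0)$ gives the claim.

*Questions for $\kappa>4$.* Let $v$ be the questioned vertex. Since $q=1$, the three observables satisfy the same equations away from $v$. Also $M^{\rm R}(v)=0$. It thus suffices to show that $M^{\rm L}(v)\ge M(v)$.

Let $\mathcal L^{\rm L}$ be the generator after the answer *left*. Let $G^{\rm L}$ be its Green's function with additional killing at $w_0$. Then
$$M^{\rm L}-M=\xi\,G^{\rm L}(\cdot,v),\qquad
\xi=\mathcal L^{\rm L}M(v)=\begin{cases}M(l)&\text{in (E)},\\ M(y)+c\,(M(l)-M(y))&\text{in (T)}.\end{cases} \tag{5.2}$$

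We claim that in a step (T),
$$M(y)\le M(l)\le6M(y). \tag{5.3}$$
The upper bound follows from the mean value property at $y$.

For the lower bound, take a path from $y$ to $w_0$ along which $M\ge M(y)$. Extended by the edge $\langle r,y\rangle$, it runs across $D$ from $r$ to $w_0$. The only edge at $r$ on the side of $l$ is the cut tip edge. Hence the walk from $l$ meets the path before being killed, and $M(l)\ge M(y)$ by optional stopping.

Since $c\ge-1/5$, the bounds (5.3) give $\xi\ge0$. This is the step that imposes $\kappa\le\kappa_*$.

In all cases $\lambda$ is unique, because $M^{\rm R}$ vanishes at the questioned vertex and $M^{\rm L}$ does not. ∎

**Lemma 5.1.** *Assumption 4.2 holds for $\kappa<8$.*

*Proof.* Let $4<\kappa<8$, so that $c>0$. By (5.2) and (5.3),
$$M(v)\le\xi\le(1+5c)M(v).$$
Since $1/\lambda=1+\xi G^{\rm L}(v,v)/M(v)$, it suffices to bound $G^{\rm L}(v,v)$ from above and below.

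The total jump rate gives $G^{\rm L}(v,v)\ge1/(6+c)$. For the upper bound, put $f=G^{\rm L}(\cdot,v)$. In the new state, $v$ is the last vertex of the left arc, and $f(w_0)=0$. Discarding the nonnegative symmetric part of the form, we get
$$f(v)=-\sum f\,\mathcal L^{\rm L}f\ \ge\ c\sum_{j\ge1}f(w_j)\big(f(w_j)-f(w_{j-1})\big)\ \ge\ \frac c2f(v)^2 .$$
Thus $G^{\rm L}(v,v)\le2/c$.

Now let $\kappa<4$ and consider a step (T). The mean value property gives $h(y)\in[1/6,5/6]$. Also $h^{\rm L}(l)\ge q/(p+q+4)$. Comparing values at $l$ and $y$ gives $h^{\rm L}\ge h^{\rm L}(l)\,h$. So $\lambda\ge h(y)h^{\rm L}(l)$ is bounded below.

Let $e_l$ and $e_y$ be the probabilities that the walk from $w_0$ first enters $\{l,y\}$ at $l$ and at $y$, respectively. By (5.1),
$$1-\lambda\ge\frac{e_l}{6(e_l+e_y)} .$$

List the neighbours of $y$ cyclically as $r,l,y_2,\dots,y_5$. Suppose that the walk can visit $y_j$ alive before entering $\{l,y\}$. Then no $y_i$ with $i<j$ lies on the right arc, since otherwise the path $r,y,y_i$ would separate $y_j$ from $w_0$.

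From $y_j$, the walk therefore reaches $l$ along $y_{j-1},\dots,y_2$ with probability bounded below. Summing over $j$ gives $e_y\le Ce_l$. ∎

### 5.2. Scaling limits of admissible functions

In this subsection the rates $p,q$ are any fixed positive numbers with $p+q\ge1$. Put $c=p-q$, and define $\beta\in(0,1)$ by $\sqrt3\cot\pi\beta=c$.

Let $f$ and $\psi$ vanish on the right arc, with $\psi(l)=0$. We have the exact identity
$$\mathcal E(f,\psi):=-\sum_v\psi(v)\mathcal Lf(v)=\int_D\big(\sqrt3\,\nabla f\cdot\nabla\psi\,dA+c\,d\psi\wedge df\big)+\frac{p+q-1}2\sum_{j=0}^k\Delta_jf\,\Delta_j\psi, \tag{5.4}$$
where $\Delta_jf=f(w_j)-f(w_{j-1})$.

To see this, note that the first integrand assigns conductance $1$ to interior edges and $1/2$ to boundary edges. The edge $\langle w_{j-1},w_j\rangle$ contributes to the left-hand side the amount
$$\frac{p+q}2\,\Delta_jf\,\Delta_j\psi+c\,\Delta_jf\,\frac{\psi(w_j)+\psi(w_{j-1})}2 .$$
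The last terms sum to $c\oint_{\partial D}\psi\,df$, and Stokes' theorem gives (5.4).

Thus $\mathcal E=\sum_\tau\mathcal E_\tau$, where $\mathcal E_\tau$ is bilinear in the gradients on $\tau$, and
$$|\mathcal E_\tau(f,\psi)|\le C|\nabla_\tau f||\nabla_\tau\psi|,\qquad\mathcal E_\tau(f,f)\ge|\nabla_\tau f|^2/C. \tag{5.5}$$

**Lemma 5.2.** *Consider a sequence of framed states with $R\to\infty$, and admissible functions $f$ with $f(v_0)$ bounded.*

(i) *On each set $\{1/K\le|\phi|\le K\}$, both $f$ and its energy $\sum_\tau|\nabla_\tau f|^2$ stay bounded.*

(ii) *Every subsequential limit, in the coordinate $z=\phi$, has the form*
$$u=A\operatorname{Im}z^\beta-B\operatorname{Im}z^{\beta-1},\qquad A,B\ge0 .$$
*Regularity at the tip implies $B=0$, and regularity at the target implies $A=0$.*

*Proof.* **Step 1: the supremum.** Let $1/K\le|\phi(v)|\le K$ and $f(v)>0$. The maximum principle gives a path along which $f\ge f(v)$ and which crosses $\{K<|z|<2K\}$ or $\{1/(2K)<|z|<1/K\}$. The two cases are alike, so consider the first.

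Start a simple random walk at the vertex $v'$ closest to $\phi^{-1}(3iK/2)$. By Section 3.2, with probability at least some $\nu>0$ it hits $\partial D$ on the left arc before leaving $\{1.1K<|z|<1.9K\}$. The same holds for the right arc.

Two such trajectories, extended by the paths of Lemma 3.1(b), separate $\{|z|\le K\}$ from $\{|z|\ge2K\}$. So one of them meets our path. A single walk therefore meets the path, no later than it hits $\partial D$, with probability at least $\nu^2/2$. Optional stopping gives $f(v')\ge\nu^2f(v)/2$, and Harnack's inequality bounds $f(v')$.

**Step 2: the energy.** Let $\chi\ge0$ be smooth and supported away from $0$ and $\infty$. Then $\mathcal E(f,\chi^2f)=0$. With $\chi_\tau=\max_\tau\chi$, Step 1 gives
$$\nabla_\tau(\chi^2f)=\chi_\tau^2\nabla_\tau f+O(\chi_\tau|\nabla_\tau\chi|).$$
By (5.5) and Cauchy–Schwarz,
$$\sum_\tau\chi_\tau^2|\nabla_\tau f|^2=O\Big(\sum_\tau|\nabla_\tau\chi|^2\Big).$$
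The right-hand side is bounded by Lemma 3.2(ii). This proves (i).

**Step 3: boundary conditions.** Any limit $u$ is nonnegative and harmonic. It has locally finite energy up to $\mathbb R\setminus\{0\}$. By (i) and Lemma 3.2(iii), it tends to zero on $(0,\infty)$.

Let $\chi$ be smooth with compact support in $\overline{\mathbb H}\setminus[0,\infty)$. Then $\mathcal E(f,\chi)=0$ for large $R$. By (i), (5.5) and Lemma 3.2(ii), the triangles whose images meet $\{\operatorname{Im}z\le\delta\}$ contribute $O(\sqrt\delta)+o(1)$. On the other triangles, the integral in (5.4) converges. Since it is conformally invariant, we obtain
$$\int_{\mathbb H}\sqrt3\,\nabla u\cdot\nabla\chi\,dA+c\,d\chi\wedge du=0 .$$

Let $F=\tilde u+iu$ be holomorphic. By the Cauchy–Riemann equations, the last identity reads
$$\int_{\mathbb H}d\chi\wedge d\big(cu-\sqrt3\,\tilde u\big)=0 .$$
So $cu-\sqrt3\tilde u$ has constant trace on $(-\infty,0)$. Choose the additive constant in $\tilde u$ so that this trace is zero.

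By Schwarz reflection, $F$ extends analytically across both half-lines. It maps $(-\infty,0)$ into $e^{i\pi\beta}\mathbb R$ and $(0,\infty)$ into $\mathbb R$.

**Step 4: identification.** Suppose that $u\not\equiv0$. Then $\arg F$ is harmonic with values in $(0,\pi)$. It equals $\pi\beta$ on $(-\infty,0)$, except at isolated zeros of $F$.

On $(0,\infty)$ the function $F$ is real and increasing. So for some $x_0\in[0,\infty]$, its argument is $\pi$ on $(0,x_0)$ and $0$ on $(x_0,\infty)$.

These boundary values determine $F$ up to a positive factor. It is $z^{\beta-1}(z-x_0)$, or $-z^{\beta-1}$ if $x_0=\infty$. This gives the stated form.

If $f$ is regular at the tip, the maximum principle and (i) bound $f$ on $\{|\phi|\le1\}$, so $B=0$. The same argument at the target gives $A=0$. ∎

### 5.3. Verifying Assumption 4.1

Return to the rates of Section 2.3 and put $\alpha=1-4/\kappa$. The choice of $c$ means that $\beta=\alpha$ if $\kappa>4$, and $\beta=\alpha+1$ if $\kappa<4$. Let $M_0$ and $M_N$ be the observables at the start and the end of the $\varepsilon$-segment.

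**Proposition 5.3.** *Fix a small $\varepsilon$. Then*
$$\frac{M_N(v)}{M_0(v_0)}=\frac{\operatorname{Im}\,(g(\phi(v))-W)^\alpha}{\operatorname{Im}\,i^\alpha}+o(1),$$
*uniformly over the outcomes of the segment and over $\phi(v)$ in compact subsets of $\mathbb H\cap\{|z|>1/2\}$. The analogous formula holds for $M_0(v)$, with $g(\phi(v))-W$ replaced by $\phi(v)$.*

*Proof.* It suffices to show that every sequence of framed states and outcomes with $R\to\infty$ has a subsequence along which the formulas hold.

By Lemma 3.3, we may assume that $g-W$ converges on $\{|z|>1/3\}$ to a holomorphic function $Z$, with $Z(z)=z+O(1)$ at infinity. The same lemma shows that the two states coincide in $\{|\phi|>1/2\}$.

Divide both observables by $M_0(v_0)+M_N(v_0)$, and call the results $f_0$ and $f_N$. Lemma 5.2, applied in the two frames, gives along a subsequence
$$f_0\to A_0\operatorname{Im}z^\alpha,\qquad f_N\to A_N\operatorname{Im}Z^\alpha .$$
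Here $A_0$ and $A_N$ are real and not both zero. It remains to prove that $A_0=A_N$.

Put $f=f_0-f_N$ on $\{|\phi|>1/2\}$. Both observables equal $1$ at $w_0$, so $f(w_0)=0$. The limit of $f$ is
$$u=(A_0-A_N)\operatorname{Im}z^\alpha+O(|z|^{\alpha-1}), \tag{5.6}$$
and the gradient of the error term is $O(|z|^{\alpha-2})$.

*The case $\kappa>4$.* In $\{|\phi|>1\}$, the function $f$ vanishes at $w_0$ and on the right arc, and it solves $\mathcal Lf=0$ elsewhere. It is bounded on $\{1\le|\phi|\le2\}$ by Lemma 5.2(i). The maximum principle then bounds it on $\{|\phi|\ge1\}$. Since $\alpha>0$, formula (5.6) forces $A_0=A_N$.

*The case $\kappa<4$.* Now $\mathcal Lf=0$ also holds at $w_0$. Let $\Gamma(v)$ be the expected time spent at $v$ by the walk from $w_0$ in the initial state, killed also at $l$.

Transposing the generator exchanges $p$ and $q$. So $\Gamma$ is admissible for the rates $(q,p)$, and it is regular at the tip. The exponent for these rates is $1-\beta=-\alpha$. By Lemma 5.2, $\Gamma/\Gamma(v_0)$ converges to a positive multiple of $w:=\operatorname{Im}z^{-\alpha}$.

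Let $\chi$ be a smooth radial function that increases from $0$ to $1$ between the radii $K\ge1$ and $2K$, with $|\nabla\chi|\le C/K$. By the definition of $\Gamma$ and the equation for $f$,
$$\mathcal E(\chi f,\Gamma)=f(w_0)=0,\qquad\mathcal E(f,\chi\Gamma)=0 .$$

Subtract these identities and divide by $\Gamma(v_0)$. Triangles on which $\chi$ is constant cancel. By (5.5) and Lemma 5.2(i), any other triangle contributes
$$O\big(|\nabla_\tau\chi|\,(|\nabla_\tau f|+|\nabla_\tau\Gamma|/\Gamma(v_0))\big).$$
As in Step 3 above, the triangles near the boundary are therefore negligible. In the limit we get
$$\Lambda(u):=\int_{\mathbb H}\sqrt3\,\nabla\chi\cdot(u\nabla w-w\nabla u)\,dA-c\,d\chi\wedge d(uw)=0 .$$

Integrating in polar coordinates and using $c=\sqrt3\cot\pi\alpha$ gives
$$\Lambda(\operatorname{Im}z^\alpha)=\sqrt3\Big(\pi\alpha-\tfrac12\sin2\pi\alpha\Big)+c\sin^2\pi\alpha=\sqrt3\,\pi\alpha\ne0 .$$
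The error term in (5.6) contributes $O(1/K)$. Letting $K\to\infty$ gives $A_0=A_N$. ∎

**Corollary 5.4.** *The oblique explorer satisfies Assumption 4.1.*

*Proof.* Fix $z\in\mathbb H$ with $|z|\ge1$, and let $v$ be a vertex closest to $\phi^{-1}(z)$. By Lemma 3.3, $v$ stays in the polygon throughout the $\varepsilon$-segment. Proposition 2.1 and optional stopping give $\mathbb E[M_N(v)]=M_0(v)$. Hence, by Proposition 5.3,
$$\mathbb E\big[\operatorname{Im}\,(g(z)-W)^\alpha\big]=\operatorname{Im}z^\alpha+o(1).$$

Using (3.1) and $\alpha-1=-4/\kappa$, we expand
$$(g(z)-W)^\alpha=z^\alpha-\alpha Wz^{\alpha-1}+2\alpha\Big(t-\frac{W^2}\kappa\Big)z^{\alpha-2}+O(\varepsilon^3).$$

The functions $\operatorname{Im}z^{\alpha-1}$ and $\operatorname{Im}z^{\alpha-2}$ are linearly independent. Choose two points $z$ at which their values form an invertible matrix, and take $R$ so large that the $o(1)$ terms are at most $\varepsilon^3$. Since $\alpha\ne0$, solving the two linear equations gives $\mathbb E[W]=O(\varepsilon^3)$ and $\mathbb E[W^2-\kappa t]=O(\varepsilon^3)$. ∎

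### 5.4. Finishing the proof of Theorem 2.3

Corollary 5.4 verifies Assumption 4.1 for all $\kappa\in(2,\kappa_*]\setminus\{4\}$. Lemma 5.1 verifies Assumption 4.2 when $\kappa<8$. Both parts of Theorem 2.3 now follow from Theorem 4.3. ∎

## References

- [ADHLM26] E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.
- [BCMR17] K. Burdzy, Z.-Q. Chen, D. Marshall, K. Ramanan. Obliquely reflected Brownian motion in nonsmooth planar domains. *Ann. Probab.* 45, 2017.
- [CDHKS14] D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen, S. Smirnov. Convergence of Ising interfaces to Schramm's SLE curves. *C. R. Math.* 352, 2014.
- [DS12] H. Duminil-Copin, S. Smirnov. Conformal invariance of lattice models. *Clay Math. Proc.* 15, 2012. arXiv:1109.1549.
- [Dub03] J. Dubédat. SLE and triangles. *Electron. Commun. Probab.* 8, 2003.
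- [Dub04] J. Dubédat. Reflected planar Brownian motions, intertwining relations and crossing probabilities. *Ann. Inst. H. Poincaré Probab. Statist.* 40, 2004.
- [EK86] S. Ethier, T. Kurtz. *Markov Processes: Characterization and Convergence.* Wiley, 1986.
- [GKMW18] E. Gwynne, A. Kassel, J. Miller, D. Wilson. Active spanning trees with bending energy on planar maps and SLE-decorated Liouville quantum gravity for κ > 8. *Comm. Math. Phys.* 358, 2018.
- [Kar19] A. Karrila. Multiple SLE type scaling limits: from local to global. arXiv:1903.10354.
- [Koj22] T. Kojar. A left passage explorer model. arXiv:2206.13709.
- [KS17] A. Kemppainen, S. Smirnov. Random curves, scaling limits and Loewner evolutions. *Ann. Probab.* 45, 2017.
- [KW16] A. Kassel, D. Wilson. Active spanning trees and Schramm–Loewner evolution. *Phys. Rev. E* 93, 2016.
- [Law05] G. Lawler. *Conformally Invariant Processes in the Plane.* AMS, 2005.
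- [Law06] G. Lawler. The Laplacian-*b* random walk and the Schramm–Loewner evolution. *Illinois J. Math.* 50, 2006.
- [LSW04] G. Lawler, O. Schramm, W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. *Ann. Probab.* 32, 2004.
- [OAI26a] OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, github.com/openai/math, 2026.
- [OAI26b] OpenAI. Self-dual random-cluster interfaces below one. Preprint, github.com/openai/math, 2026.
- [Pom92] Ch. Pommerenke. *Boundary Behaviour of Conformal Maps.* Springer, 1992.
- [Sch00] O. Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. *Israel J. Math.* 118, 2000.
- [Smi01] S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris* 333, 2001.
- [SS05] O. Schramm, S. Sheffield. Harmonic explorer and its convergence to SLE(4). *Ann. Probab.* 33, 2005.
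- [SS09] O. Schramm, S. Sheffield. Contour lines of the two-dimensional discrete Gaussian free field. *Acta Math.* 202, 2009.
- [SSu12] S. Sheffield, N. Sun. Strong path convergence from Loewner driving function convergence. *Ann. Probab.* 40, 2012.
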